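# Cube-root asymptotics of the cross-validated lasso in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lasso regularization path in a Gaussian linear model whose dimension $p$ is proportional to the sample size $n$. We find the limit distribution of the penalty weight selected by leave-one-out cross-validation. Its distance to the optimal weight, multiplied by $n^{1/3}$, converges to an explicit multiple of Chernoff's distribution, and the excess prediction error is of exact order $n^{-2/3}$. The reason is a functional central limit theorem: along the path, the centered number of selected variables is locally a Brownian motion. The theory also covers generalized cross-validation and, under a curvature condition, Mallows' $C_p$ and AIC. Smoothing the criterion along the path reduces the excess error to $n^{-1+\epsilon}$.

## 1. Introduction

Consider the linear model $y=X\beta+\varepsilon$, with $X$ an $n\times p$ matrix, and the lasso path
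$$
\hat\beta(\lambda)=\operatorname*{Argmin}_{b\in\mathbb R^p}\ \tfrac12\|y-Xb\|^2+\lambda\|b\|_1,\qquad\lambda>0 .
$$
Let $r(\lambda)=y-X\hat\beta(\lambda)$ be the residual and $S(\lambda)$ the support of $\hat\beta(\lambda)$. Let $\hat\beta^{(i)}(\lambda)$ be the lasso computed without observation $i$. In practice $\lambda$ is chosen by minimizing a criterion such as
$$
\mathrm{CV}(\lambda)=\frac1n\sum_{i=1}^n\big(y_i-(X\hat\beta^{(i)}(\lambda))_i\big)^2
\quad\text{or}\quad
\mathrm{GCV}(\lambda)=\frac{\|r(\lambda)\|^2/n}{(1-|S(\lambda)|/n)^2}.
$$

This practice led Germain and Roueff (2009) to prove that, for fixed $p$, the limit theorem of Knight and Fu (2000) holds for the path as a function of $\lambda$. The question behind their work is how the data-driven estimator behaves. For smooth problems, limit laws of selected tuning parameters go back to Härdle, Hall and Marron (1988); see also Dæhlen, Hjort and Hobæk Haff (2026). Maillard (2021) found a Brownian approximation for hold-out criteria in density estimation.

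For the high-dimensional lasso, the available results are risk bounds and consistency theorems. Chetverikov, Liao and Chernozhukov (2021) bound the error of $K$-fold cross-validation under sparsity. When $p$ is proportional to $n$, Bayati and Montanari (2012) computed the limiting risk, and Mousavi, Maleki and Baraniuk (2018) studied its shape. Miolane and Montanari (2021) and Celentano, Montanari and Wei (2023) made the approximation uniform in $\lambda$, which justifies data-driven tuning to first order. Bellec (2023) showed that GCV estimates the error at a fixed $\lambda$ at rate $n^{-1/2}$. Zhu and Jiang (2026) proved that the minimizers of CV and GCV converge in probability to the optimal weight, while fixed-$K$ cross-validation generally has a different limit.

To our knowledge, neither the exact rate nor the limit law of the selected weight was known in this regime. Even a uniform $n^{-1/2}$ approximation of the criterion would only give the rate $n^{-1/4}$. We determine both, under the following assumption.

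**Assumption 1.**

1. The entries of $X$ are i.i.d. $\mathcal N(0,1/n)$, and $\varepsilon\sim\mathcal N(0,\sigma^2I_n)$ is independent of $X$, with $\sigma>0$.
2. $p/n\to\gamma\in(0,\infty)$.
3. The coordinates of $\beta$ are deterministic and uniformly bounded. Their empirical distribution $\nu_n$ converges weakly to some $\nu\neq\delta_0$.

The prediction error on a new observation is then $\sigma^2+L_n(\lambda)$, where $L_n(\lambda)=\|\hat\beta(\lambda)-\beta\|^2/n$.

Let $B\sim\nu_n$ and $Z\sim\mathcal N(0,1)$ be independent, and write $\langle\cdot\rangle=(p/n)\,\mathbb E[\cdot]$. Put $\mathrm{soft}(w;\theta)=\operatorname{sgn}(w)(|w|-\theta)_+$. Inside brackets we use the notation
$$
w=B+\tau Z,\quad b=\mathrm{soft}(w;\theta),\quad h=b-B,\quad s=\operatorname{sgn}w,\quad S=\{|w|>\theta\}.
$$
The state evolution equations define $\tau,\theta>0$ as functions of $\lambda$:
$$
\tau^2=\sigma^2+\langle h^2\rangle,\qquad \lambda=\theta\omega,\qquad\text{where } \omega=1-d,\quad d=\langle\mathbb 1_S\rangle. \tag{1}
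$$
We also set
$$
\alpha=\frac\theta\tau,\quad m=\langle hs\mathbb 1_S\rangle,\quad V=\sigma^2+\langle h^2\mathbb 1_{S^c}\rangle,\quad \Xi=d+\frac{m^2}V,\quad c=\frac1{\omega+\alpha^2\Xi}.
$$
These quantities depend on $n$. Their limits are obtained by replacing $(p/n,\nu_n)$ with $(\gamma,\nu)$.

The function $R_n=\tau^2-\sigma^2$ has a unique minimizer $\lambda_n^*$, which converges to the unique minimizer $\lambda^*$ of the limit $R$ (Lemma 1). Using the limiting quantities at $\lambda^*$, define the positive constants
$$
\kappa_*=\frac{c\alpha d}{\tau}\,\mathbb E\Big|1+\sqrt{d/\omega}\,Z\Big|,\qquad
R''_*=\frac{2c^2(\tau^2-V)}{V},\qquad
K_*=\Big(\frac{4\tau^2\sqrt{\kappa_*}}{\omega R''_*}\Big)^{2/3}.
$$
Let $W$ be a standard two-sided Brownian motion. The variable $\mathcal Z=\operatorname{Argmin}_t\{W(t)+t^2\}$ has Chernoff's distribution. We write $\rightsquigarrow$ for weak convergence, and $\ell^\infty_o(\mathbb R)$ for the locally bounded functions with the topology of uniform convergence on compact sets.

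**Theorem 1.** *Suppose that Assumption 1 holds. Let $\Lambda\subset(0,\infty)$ be a compact interval with $\lambda^*$ in its interior, and let $\hat\lambda$ minimize $\mathrm{CV}$ over $\Lambda$. Then*
$$
n^{1/3}(\hat\lambda-\lambda_n^*)\rightsquigarrow K_*\mathcal Z,
\qquad
n^{2/3}\Big(L_n(\hat\lambda)-\min_\Lambda L_n\Big)\rightsquigarrow\tfrac12R''_*K_*^2\mathcal Z^2 .
$$
*The first limit is unchanged if $\lambda_n^*$ is replaced by a minimizer of $L_n$ over $\Lambda$. The same conclusions hold for a minimizer of $\mathrm{GCV}$, which differs from $\hat\lambda$ by $o_P(n^{-1/3})$.*

**Theorem 2.** *Under Assumption 1, with $\tau$ and $\omega$ taking their limiting values at $\lambda^*$,*
$$
n^{2/3}\big\{\mathrm{CV}(\lambda_n^*+tn^{-1/3})-\mathrm{CV}(\lambda_n^*)\big\}
\rightsquigarrow\frac{2\tau^2\sqrt{\kappa_*}}{\omega}\,W(t)+\frac{R''_*}2t^2
\quad\text{in }\ell^\infty_o(\mathbb R).
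$$
*In particular, the number of local minima of $\mathrm{CV}$ within distance $n^{-1/3}$ of $\lambda_n^*$ tends to infinity in probability.*

**Remark 1.** The function CV is continuous, and the lasso is a convex problem. Nevertheless $\hat\lambda$ has the cube-root behavior that Kim and Pollard (1990) identified for discontinuous contrasts. The constant $\kappa_*$ measures the density of knots of the path. A window of length $\delta$ contains about $n\kappa_*\delta$ changes of the support, whose net effect on CV fluctuates on the scale $\sqrt{\delta/n}$. This balances the curvature term $\delta^2$ when $\delta=n^{-1/3}$.

**Remark 2.** There is no sparsity assumption and no ridge term, and $\gamma$ may exceed one.

Section 2 replaces the law of the data by a model with independent coordinates. Section 3 describes the path locally and states the functional central limit theorem. Section 4 derives the limit law for a general selection criterion. Section 5 gives the applications, including the proofs of Theorems 1 and 2, and Section 6 concludes. The remaining proofs are in the appendix.

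## 2. A planted representation

Assumption 1 is in force from now on. The weight $\lambda$ and the noise level $\sigma$ range over compact subsets of $(0,\infty)$, and $C$ denotes a constant that may change from line to line.

An event holds *with overwhelming probability* (w.o.p.) if, for every $N$, its complement has probability at most $n^{-N}$ for large $n$, uniformly in the parameters. As in random matrix theory, $Y\prec y$, or $Y=O_\prec(y)$, means that $|Y|\le n^\epsilon y$ w.o.p. for every $\epsilon>0$. Such bounds survive polynomially many union bounds. For variables whose moments grow at most polynomially, they are equivalent to bounds on all moments, and so they survive conditional expectation.

**Lemma 1.** *The system (1) has a unique solution. It is smooth in $(\lambda,\sigma)$, and it converges to the limiting solution locally uniformly with all derivatives. Its derivatives in $\lambda$ satisfy*
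$$
\alpha'=\frac c\tau,\qquad \tau'=-\frac{c\tau m}V,\qquad \frac{\omega'}\omega=\frac{1-c\omega}\lambda+\frac{cm}V. \tag{2}
$$
*The function $R$ has exactly one critical point $\lambda^*$. At this point $m=0$ and $R''=R''_*>0$. The analogous statement holds for $R_n$ when $n$ is large.*

For fixed $\lambda$ and arbitrary $\tau,\omega>0$, define a law $Q_{\tau,\omega}$ on $(X,\varepsilon)$ by choosing the solution first. Draw independently $w\sim\mathcal N(\beta,\tau^2I_p)$, $r\sim\mathcal N(0,\omega^2\tau^2I_n)$, and an $n\times p$ matrix $G$ with i.i.d. $\mathcal N(0,1/n)$ entries. Put
$$
b=\mathrm{soft}(w;\lambda/\omega),\quad g=\omega(w-b),\quad h=b-\beta,\quad v^2=\sigma^2+\frac{\|h\|^2}n,\quad\Sigma=I-\frac{hh^T}{nv^2},
$$
$$
X=\frac{rg^T}{\|r\|^2}+\tilde X,\qquad \tilde X=\Big(I-\frac{rr^T}{\|r\|^2}\Big)G\,\Sigma^{1/2},\qquad\varepsilon=r+Xh. \tag{3}
$$
Then $y-Xb=r$ and $X^Tr=g\in\lambda\,\partial\|b\|_1$, so $b$ is a lasso solution. Let $Q$ be this law when $(\tau,\omega)$ solves (1), and let $P$ be the true law.

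**Theorem 3.** *For every $N$ there is $C_N$ such that, for large $n$ and every event $E$ concerning $(X,\varepsilon)$,*
$$
P(E)\le n^{-N}+n^{C_N}Q(E)^{1/4}.
$$
*Hence whatever holds w.o.p. under $Q$ also holds w.o.p. under $P$.*

The proof starts from a Kac–Rice type density for the solution and its subgradient; compare Zhou (2014) for fixed designs. The idea of transferring rare events from a planted model is that of Achlioptas and Coja-Oghlan (2008).

## 3. Local behavior of the regularization path

### 3.1. Reduction to the variables near the threshold

Fix $\lambda$. Write $b=\hat\beta(\lambda)$, $r=r(\lambda)$, $h=b-\beta$, $g=X^Tr$ and $s_j=\operatorname{sgn}g_j$. The signed distance of variable $j$ to the threshold is
$$
x_j=\omega|b_j|+|g_j|-\lambda .
$$
Under $Q$ it equals $\omega(|w_j|-\theta)$. For $\ell\in\{0\}\cup[n^{-1},n^{-1/5}]$, split the variables into
$$
T=\{j:x_j>\ell\},\qquad A=\{j:|x_j|\le\ell\},\qquad J=\{j:x_j<-\ell\}.
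$$
Let $P_T$ be the orthogonal projection onto the span of $X_T$, and define
$$
\dot b=-(X_T^TX_T)^{-1}s_T,\qquad\dot r=-X_T\dot b,\qquad \dot x_j=s_jX_j^T\dot r-1\quad(j\in A),
$$
$$
U=(I-P_T)X_A\operatorname{diag}(s_A),\qquad M=U^TU .
$$
For $\ell=0$, the vectors $\dot b$ and $\dot r$ are almost surely the derivatives of $\hat\beta_{S(\lambda)}$ and $r$ at $\lambda$.

**Lemma 2.** *The following statements hold under $Q$.*

*(a) We have $|A|\prec n\ell$ and $\|M-\omega I\|\prec\sqrt\ell$. W.o.p., $\|X\|\le C$ and the least singular value of $X_{T\cup A}$ is at least $1/C$.*

*(b) Entrywise, $U=(I-P_T)G^\circ+O_\prec(1/n)$, where $G^\circ$ has i.i.d. $\mathcal N(0,1/n)$ entries given $(w,r,X_T)$.*

*(c) There is $\zeta\sim\mathcal N(0,I_p)$, independent of $(w,r)$, such that, up to errors $O_\prec(\ell+n^{-1/2})$,*
$$
\dot b_j=-c\Big[s_j+\frac mVh_j+\sqrt{\Xi/\omega}\,\zeta_j\Big]\quad(j\in T),
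$$
$$
X_j^T\dot r=\frac{1-c\omega}\lambda g_j-c\omega\Big[\frac mVh_j+\sqrt{\Xi/\omega}\,\zeta_j\Big]\quad(j\notin T).
$$

For $j\in A$ we have $s_jg_j=\lambda+O(\ell)$ and $h_j=-\beta_j+O(\ell)$. Therefore
$$
\dot x_j=-c\omega\Big[1-\frac mVs_j\beta_j+\sqrt{\Xi/\omega}\,s_j\zeta_j\Big]+O_\prec(\ell+n^{-1/2}). \tag{4}
$$

The next lemma shows that a small perturbation can only change the status of the variables in $A$.

**Lemma 3.** *Let $0<a\le1/20$, $n^{-1}\le\eta\le n^{-1/4}$ and $\ell=n^a\eta$. Fix a line segment in the ball of radius $2\eta\sqrt n$ of $\mathbb R^n$. The following holds w.o.p., under $Q$ and under $P$, simultaneously for $\Delta y$ in this segment and $|\Delta\lambda|\le\eta$.*

*The lasso with response $y+\Delta y$ and weight $\lambda+\Delta\lambda$ is $C$-Lipschitz in $(\Delta y,\sqrt n\Delta\lambda)$. Its support is $T\cup\operatorname{supp}\xi$ and its residual is*
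$$
r+(I-P_T)\Delta y+\Delta\lambda\,\dot r-U(\xi-\xi^0). \tag{5}
$$
*Here $\xi^0=(x_A)_+/\omega$, and $\xi$ minimizes over $\mathbb R_+^A$ the function*
$$
\tfrac12\xi^TM\xi-\xi^T\big\{x_A+\Delta\lambda\,\dot x+U^T\Delta y+(M-\omega I)\xi^0\big\}. \tag{6}
$$

### 3.2. Uniform expansions

Let $\Lambda\subset(0,\infty)$ be a compact interval and set $D_n(\lambda)=|S(\lambda)|-n\,d(\lambda)$.

**Proposition 1.** *Let $E_n$ be either $L_n-R_n$ or $\|r\|^2/n-\omega^2\tau^2$. Simultaneously for $\lambda,\lambda'\in\Lambda$,*
$$
E_n(\lambda)\prec n^{-1/2},\qquad E_n(\lambda)-E_n(\lambda')\prec n^{-1/2}|\lambda-\lambda'|+n^{-1}, \tag{7}
$$
$$
D_n(\lambda)\prec n^{1/2},\qquad D_n(\lambda)-D_n(\lambda')\prec\sqrt{n|\lambda-\lambda'|}+1 . \tag{8}
$$

Leave-one-out cross-validation can be expressed through these quantities with an error smaller than $n^{-2/3}$.

**Proposition 2.** $\ \sup_{\lambda\in\Lambda}|\mathrm{CV}(\lambda)-\mathrm{GCV}(\lambda)|\prec n^{-3/4}$.

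The approximation of CV by GCV was derived heuristically by Obuchi and Kabashima (2016). Related consistency results are due to Rahnama Rad and Maleki (2020), Auddy et al. (2023) and Bellec (2025).

### 3.3. Functional central limit theorem

With $\phi$ the standard normal density, and using the limiting quantities, define
$$
\kappa(\lambda)=\frac c\tau\sum_{\iota=\pm1}\Big\langle\phi\Big(\alpha-\frac{\iota B}\tau\Big)\Big|1-\frac{\iota mB}V+\sqrt{\Xi/\omega}\,Z\Big|\Big\rangle>0 .
$$

**Theorem 4.** *Let $\lambda_n\to\lambda_0$, an interior point of $\Lambda$, and put*
$$
\bar D_n(t)=n^{-1/3}\{D_n(\lambda_n+tn^{-1/3})-D_n(\lambda_n)\}.
$$
*Then $\bar D_n\rightsquigarrow\sqrt{\kappa(\lambda_0)}\,W$ in $\ell^\infty_o(\mathbb R)$. Moreover, for every $\epsilon>0$,*
$$
\lim_{K\to\infty}\limsup_{n}P\Big(\sup\big\{|\bar D_n(t)|/t^2:\ |t|\ge K,\ \lambda_n+tn^{-1/3}\in\Lambda\big\}>\epsilon\Big)=0 . \tag{9}
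$$

Linearizing the path at $\lambda_n$ is not enough to prove this. Heuristically, over a window of length $n^{-1/3}$ it misclassifies about $n^{1/2}$ variables, which exceeds the $n^{1/3}$ fluctuations of interest. We instead reveal all but a small part of the noise and work with the remaining part. The errors are controlled by writing the support size as a divergence, as in the second-order Stein method of Bellec and Zhang (2021).

## 4. Selection of the penalty weight

Let $\Psi$ be a smooth function on $(0,\infty)\times(0,1)$ and consider
$$
\mathcal C_n(\lambda)=\Psi\big(\|r(\lambda)\|^2/n,\ |S(\lambda)|/n\big),
$$
with the value $+\infty$ outside the domain of $\Psi$. Let $\psi_n=\Psi(\omega^2\tau^2,d)$, and let $\psi$ be its limit.

**Theorem 5.** *Suppose that $\psi$ has a unique minimizer $\lambda_0$ on $\Lambda$, that $\lambda_0$ is interior, and that $\psi''(\lambda_0)>0$. Let $\Psi_2$ be the derivative of $\Psi$ in its second argument at the corresponding limiting point, and suppose that $\Psi_2\ne0$. Let $\lambda_n$ minimize $\psi_n$ on $\Lambda$. Then, in $\ell^\infty_o(\mathbb R)$,*
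$$
\mathbb L_n(t):=n^{2/3}\{\mathcal C_n(\lambda_n+tn^{-1/3})-\mathcal C_n(\lambda_n)\}\rightsquigarrow|\Psi_2|\sqrt{\kappa(\lambda_0)}\,W(t)+\tfrac12\psi''(\lambda_0)t^2 .
$$
*Every $\hat\lambda\in\Lambda$ with $\mathcal C_n(\hat\lambda)\le\inf_\Lambda\mathcal C_n+o_P(n^{-2/3})$ satisfies*
$$
n^{1/3}(\hat\lambda-\lambda_n)\rightsquigarrow\Big(\frac{4\Psi_2^2\,\kappa(\lambda_0)}{\psi''(\lambda_0)^2}\Big)^{1/3}\mathcal Z .
$$
*Any two such near minimizers differ by $o_P(n^{-1/3})$.*

*Proof.* By Lemma 1, $\lambda_n\to\lambda_0$ and $\psi_n(\lambda)-\psi_n(\lambda_n)\ge(\lambda-\lambda_n)^2/C$ on $\Lambda$. Expand $\Psi$ to first order around $(\omega^2\tau^2,d)(\lambda)$. By Proposition 1 the remainder is $O_\prec(1/n)$. Subtracting the expansion at $\lambda_n$ and using (7) and (8) gives, simultaneously for all admissible $t$,
$$
\mathbb L_n(t)=n^{2/3}\{\psi_n(\lambda_n+tn^{-1/3})-\psi_n(\lambda_n)\}+(\Psi_2+o(1))\bar D_n(t)+O_\prec\big(n^{-1/6}(1+|t|)\big).
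$$
The convergence of $\mathbb L_n$ now follows from Theorem 4. The quadratic lower bound and (9) show that $n^{1/3}(\hat\lambda-\lambda_n)$ is tight.

The limit process is continuous and has an almost surely unique minimizer (Kim and Pollard, 1990, Lemma 2.6). Tight near minimizers therefore converge weakly to that minimizer, by the argmin theorem (van der Vaart and Wellner, 1996, Theorem 3.2.2). Brownian scaling gives the constant. Applying the same theorem to $(t,t')\mapsto\mathbb L_n(t)+\mathbb L_n(t')$ gives the last assertion. ∎

## 5. Examples

### 5.1. Leave-one-out and generalized cross-validation

*Proof of Theorems 1 and 2.* For GCV we have $\Psi(q,d)=q/(1-d)^2$. Hence $\psi_n=\sigma^2+R_n$ and $\Psi_2=2\tau^2/\omega$, and Lemma 1 verifies the hypotheses of Theorem 5. At $\lambda^*$ we have $m=0$, so $\Xi=d$, and identity (11) below gives $\kappa(\lambda^*)=\kappa_*$.

By Proposition 2, CV and GCV have the same local limit, and $\hat\lambda$ is a near minimizer of GCV in the sense of Theorem 5. This proves the limit law of $\hat\lambda$, the comparison with GCV and the convergence in Theorem 2.

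By (7), simultaneously on $\Lambda$,
$$
L_n(\lambda)-L_n(\lambda_n^*)=R_n(\lambda)-R_n(\lambda_n^*)+O_\prec\big(n^{-1/2}|\lambda-\lambda_n^*|+n^{-1}\big). \tag{10}
$$
Thus every minimizer of $L_n$ is $\lambda_n^*+O_\prec(n^{-1/2})$, and $\min_\Lambda L_n=L_n(\lambda_n^*)+O_\prec(n^{-1})$. A Taylor expansion of $R_n$ in (10) gives the limit law of the excess error.

Finally, fix $N$. Consider the functions $F$ on $[-1,1]$ for which there are $N$ disjoint intervals, each containing a point where $F$ is strictly smaller than at both endpoints. This set is open for the sup norm and contains the limit process almost surely. A continuous function in this set has at least $N$ local minima. The portmanteau theorem completes the proof. ∎

### 5.2. Mallows' $C_p$ and Akaike's criterion

With $|S(\lambda)|$ as the number of degrees of freedom (Zou, Hastie and Tibshirani, 2007), these criteria correspond to $\Psi(q,d)=q+2\sigma^2d$ and $\Psi(q,d)=\log q+2d$. Whenever their limit $\psi$ has a unique, interior and nondegenerate minimum on $\Lambda$, Theorem 5 applies with $\Psi_2=2\sigma^2$ and $\Psi_2=2$ respectively. The centering is the minimizer of their own $\psi_n$, which need not be $\lambda_n^*$.

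### 5.3. A smoothed criterion with a faster rate

The order $n^{-2/3}$ is a property of cross-validation and can be improved. Smoothed risk estimates appear in Deledalle et al. (2014) and Mousavi, Maleki and Baraniuk (2018). Here we smooth along the path.

Fix $k\ge2$ and a smooth compactly supported kernel with integral one, whose moments of orders $1,\dots,k-1$ vanish. Convolve GCV with this kernel at bandwidth $\delta_n=n^{-1/(2k+1)}$. Let $\tilde\lambda$ minimize the result over the interval $\Lambda$ of Theorem 1.

**Corollary 1.** *We have $\tilde\lambda-\lambda_n^*\prec n^{-k/(2k+1)}$ and $L_n(\tilde\lambda)-\min_\Lambda L_n\prec n^{-2k/(2k+1)}$.*

*Proof.* Apply Proposition 1 on a slightly larger interval. It shows that the increments of $\mathrm{GCV}-R_n$ are $O_\prec(\sqrt{|\lambda-\lambda'|/n}+1/n)$. The derivative of the smoothed criterion is therefore $R_n'+O_\prec(\delta_n^k+(n\delta_n)^{-1/2})$, simultaneously on $\Lambda$. Lemma 1 gives $R_n'(\lambda)\operatorname{sgn}(\lambda-\lambda_n^*)\ge|\lambda-\lambda_n^*|/C$ on $\Lambda$. This yields the first bound, and (10) yields the second. ∎

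For large $k$, this rule has excess error $O_P(n^{-1+\epsilon})$. Already for $k=2$, its excess error is negligible compared with that of leave-one-out cross-validation.

## 6. Conclusion

When $p$ is proportional to $n$, the loss and the residual sum of squares vary regularly along the lasso path, while the model size is locally Brownian. Cross-validation inherits this roughness. As a result, it selects the weight at rate $n^{-1/3}$, with a Chernoff limit and an excess error of exact order $n^{-2/3}$.

Our proofs use the isotropic Gaussian design, the Gaussian noise, and a compact search interval bounded away from zero. We have not treated correlated designs, or other contrasts such as generalized linear models and least absolute deviations.

## References

- Achlioptas, D. and Coja-Oghlan, A. (2008). Algorithmic barriers from phase transitions. *Proc. FOCS*.
- Auddy, A., Zou, H., Rahnama Rad, K. and Maleki, A. (2023). Approximate leave-one-out cross validation for regression with $\ell_1$ regularizers. arXiv:2310.17629.
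- Bayati, M. and Montanari, A. (2012). The LASSO risk for Gaussian matrices. *IEEE Trans. Inform. Theory* 58.
- Bellec, P. C. (2023). Out-of-sample error estimation for M-estimators with convex penalty. *Inf. Inference* 12.
- Bellec, P. C. (2025). Simultaneous analysis of approximate leave-one-out cross-validation and mean-field inference. arXiv:2501.02624.
- Bellec, P. C. and Zhang, C.-H. (2021). Second-order Stein: SURE for SURE and other applications in high-dimensional inference. *Ann. Statist.* 49.
- Celentano, M., Montanari, A. and Wei, Y. (2023). The Lasso with general Gaussian designs with applications to hypothesis testing. *Ann. Statist.* 51.
- Chetverikov, D., Liao, Z. and Chernozhukov, V. (2021). On cross-validated Lasso in high dimensions. *Ann. Statist.* 49.
- Dæhlen, I., Hjort, N. L. and Hobæk Haff, I. (2026). The asymptotic effect of tuning parameters. arXiv:2603.27679.
- Deledalle, C.-A., Vaiter, S., Fadili, J. and Peyré, G. (2014). Stein Unbiased GrAdient estimator of the Risk (SUGAR) for multiple parameter selection. arXiv:1405.1164.
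- Germain, J.-F. and Roueff, F. (2009). Weak convergence of the regularization path in penalized M-estimation. Revised preprint.
- Härdle, W., Hall, P. and Marron, J. S. (1988). How far are automatically chosen regression smoothing parameters from their optimum? *J. Amer. Statist. Assoc.* 83.
- Kim, J. and Pollard, D. (1990). Cube root asymptotics. *Ann. Statist.* 18.
- Knight, K. and Fu, W. (2000). Asymptotics for lasso-type estimators. *Ann. Statist.* 28.
- Maillard, G. (2021). Local asymptotics of cross-validation in least-squares density estimation. arXiv:2106.09962.
- Meckes, E. (2019). *The Random Matrix Theory of the Classical Compact Groups*. Cambridge.
- Miolane, L. and Montanari, A. (2021). The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. *Ann. Statist.* 49.
- Mousavi, A., Maleki, A. and Baraniuk, R. G. (2018). Consistent parameter estimation for LASSO and approximate message passing. *Ann. Statist.* 46.
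- Nualart, D. (2006). *The Malliavin Calculus and Related Topics*, 2nd ed. Springer.
- Obuchi, T. and Kabashima, Y. (2016). Cross validation in LASSO and its acceleration. *J. Stat. Mech.*
- Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. *Lecture Notes in Math.* 1206.
- Rahnama Rad, K. and Maleki, A. (2020). A scalable estimate of the out-of-sample prediction error via approximate leave-one-out cross-validation. *J. R. Stat. Soc. B* 82.
- Tibshirani, R. J. (2013). The lasso problem and uniqueness. *Electron. J. Stat.* 7.
- Tibshirani, R. J. and Taylor, J. (2012). Degrees of freedom in lasso problems. *Ann. Statist.* 40.
- van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes*. Springer.
- Zhou, Q. (2014). Monte Carlo simulation for lasso-type problems by estimator augmentation. *J. Amer. Statist. Assoc.* 109.
- Zhu, L. and Jiang, J. (2026). A sharp boundary for cross-validated lasso penalties. arXiv:2612.48699.
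- Zou, H., Hastie, T. and Tibshirani, R. (2007). On the "degrees of freedom" of the lasso. *Ann. Statist.* 35.

## Appendix: detailed proofs

Besides Bernstein's inequality and the standard bounds on extreme singular values of Gaussian matrices, we use three known facts.

**(F1)** For almost every $X$, the lasso is unique for all $y$ and $\lambda>0$, and $X_{S(\lambda)}$ has full column rank. The path is continuous and piecewise linear. The fit $y\mapsto X\hat\beta(\lambda)$ is 1-Lipschitz, with Jacobian $P_{S(\lambda)}$ almost everywhere (Tibshirani, 2013; Tibshirani and Taylor, 2012).

**(F2)** Let $Z$ be a standard Gaussian vector, $\mathsf u$ a Lipschitz vector field and $F$ a locally Lipschitz function of polynomial growth. For $q\ge2$, with $C_q$ independent of the dimension,
$$
\|\operatorname{div}\mathsf u-Z^T\mathsf u\|_{L^q}\le C_q\big\|\,\|\mathsf u\|+\|\nabla\mathsf u\|_{\rm HS}\big\|_{L^q},\qquad
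\|F-\mathbb EF\|_{L^q}\le C_q\big\|\,\|\nabla F\|\,\big\|_{L^q}.
$$
These are Meyer's inequality (Nualart, 2006, Section 1.5) and the $L^q$ Poincaré inequality (Pisier, 1986).

**(F3)** A function on $SO(n)$ that is 1-Lipschitz for the Hilbert–Schmidt norm has sub-Gaussian deviations from its Haar mean, of order $n^{-1/2}$ (Meckes, 2019, Chapter 5).

### Proof of Lemma 1

Existence and uniqueness in (1) are due to Bayati and Montanari (2012); see also Miolane and Montanari (2021). Put $u=1/\tau$ and
$$
f=\langle\phi(\alpha-uB)+\phi(\alpha+uB)\rangle,\qquad f_1=\langle B\{\phi(\alpha-uB)-\phi(\alpha+uB)\}\rangle .
$$
Gaussian integration by parts and the first equation of (1) give
$$
um=f-\alpha d,\qquad \tau f_1=V-\omega\tau^2-\theta m,\qquad\langle h(w-b)\rangle=\sigma^2-\omega\tau^2. \tag{11}
$$
The system (1) reads $F(u,\alpha)=0$, where
$$
F_1=\sigma^2u^2+\langle(\mathrm{soft}(uB+Z;\alpha)-uB)^2\rangle-1,\qquad F_2=\alpha(1-d)-\lambda u .
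$$
At a solution, its Jacobian is
$$
\begin{pmatrix}2uV&-2um\\-\lambda-\alpha f_1&\omega+\alpha f\end{pmatrix}.
$$
By (11), $\lambda+\alpha f_1=\alpha uV-\alpha^2m$ and $\omega+\alpha f=\omega+\alpha^2d+\alpha um$. The determinant is therefore $2uV/c>0$. Since $F$ converges locally uniformly with all derivatives as $n\to\infty$, the implicit function theorem gives the smoothness, the convergence and (2).

By (2), $R'=-2c\tau^2m/V$. At a zero of $m$ we have $u'=0$, and (11) gives
$$
um'=\alpha'\,\partial_\alpha(f-\alpha d)=\alpha'(uf_1-d)=\alpha'(u^2V-1).
$$
Hence $R''=2c^2(\tau^2-V)/V$, which is positive because $\tau^2-V=\langle h^2\mathbb 1_S\rangle$. Every critical point is thus a strict local minimum, so there is at most one.

To construct one, fix $u>0$ and note that $\partial_\alpha F_1=-2um$. We have $m>0$ at $\alpha=0$. For large $\alpha$, $m=\langle(|w|-\theta-sB)\mathbb 1_S\rangle$ is negative. Indeed, conditionally on $S$, the mean of $|w|-\theta$ tends to $0$ and that of $sB$ tends to $\operatorname{ess\,sup}|B|>0$. So $\min_\alpha F_1(u,\alpha)$ is attained at a point where $m=0$.

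This minimum is continuous in $u$, tends to $-1$ as $u\to0$, and is positive at $u=1/\sigma$. Choose $u$ at which it vanishes. The last identity in (11) then gives $\omega\tau^2=\sigma^2+\langle Bw\mathbb 1_{S^c}\rangle\ge\sigma^2$. Hence $\lambda=\theta\omega$ is positive, and it is a critical point. ∎

### Proof of Theorem 3

**Step 1: an exact density.** Fix a support $S$ of size $k\le n$ and its signs $s_S$. For given $X$, the map $(b_S,r)\mapsto\varepsilon=r+X(b-\beta)$ is a bijection from $\mathbb R^k\times\{r:X_S^Tr=\lambda s_S\}$ onto $\mathbb R^n$. Its Jacobian is $\det(X_S^TX_S)^{1/2}$.

Write $X=rg^T/\|r\|^2+\tilde X$, where the columns of $\tilde X$ are orthogonal to $r$. By the co-area formula, the measures
$$
\det(X_S^TX_S)^{-1/2}\,dX_S\,d\mathcal H^{n-k}(r)\quad\text{and}\quad\|r\|^{-k}\,dr\,d\tilde X_S
$$
coincide on $\{X_S^Tr=\lambda s_S\}$. Also $dX_{S^c}=\|r\|^{k-p}\,dg_{S^c}\,d\tilde X_{S^c}$. Thus, on the region where the lasso optimality conditions hold, $(b_S,g_{S^c},r,\tilde X)$ has $P$-density
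$$
\|r\|^{-p}\,\phi_{1/\sqrt n}(X)\,\phi_\sigma(r+Xh)\,\det(X_S^TX_S).
$$
Here $\phi_\sigma$ denotes the density of i.i.d. $\mathcal N(0,\sigma^2)$ coordinates.

Put $\rho=\|r\|/\sqrt n$ and $\Theta=\rho^2+g^Th/n$. Separating the direction of $r$ from its orthogonal complement, the density becomes
$$
\phi_\rho(g)\;\phi_\sigma(\sqrt n\,\Theta/\rho)\;(2\pi v^2)^{-(n-1)/2}\;\mathcal G(\tilde X)\;\det(X_S^TX_S), \tag{12}
$$
where $\mathcal G$ is the conditional density of $\tilde X$ in (3).

Under $Q_{\tau,\omega}$, the density of $(b_S,g_{S^c},r)$ is
$$
q_{\tau,\omega}=\omega^{k-p}\,\phi_\tau(h+g/\omega)\,\phi_{\omega\tau}(r).
$$
Take $\tau=v$ and $\omega=\rho/v$, and let $\hat d=k/n$. Expanding the squares shows that the product of the first three factors of (12) equals
$$
q_{\tau,\omega}\;\frac v\sigma\;\exp\Big\{n\Big[1-\omega+(1-\hat d)\log\omega-\frac{(\Theta-\sigma^2\omega)^2}{2\sigma^2\rho^2}\Big]\Big\}. \tag{13}
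$$

**Step 2: the determinant.** Outside an event of exponentially small $P$-probability, $\|X\|\le C$ and $1\le\|y\|\le C\sqrt n$. Comparing $b$ with $0$ then gives $\|b\|_1\le Cn$ and $\rho\le C$. Moreover, either $r=y$ or $\lambda\le\|X\|\|r\|$. We may therefore restrict attention to the region
$$
\mathcal D=\{k\le n,\ \|b\|_1\le Cn,\ n^{-1}\le\rho\le C\}.
$$

Under $\mathcal G$, and for $k\ge1$, Gram–Schmidt orthogonalization shows that $\det(X_S^TX_S)$ has the law of
$$
\det\Sigma_{SS}\ \Big(\frac{g_S^T\Sigma_{SS}^{-1}g_S}{\|r\|^2}+\frac{\chi^2_{n-k}}n\Big)\prod_{i=1}^{k-1}\frac{\chi^2_{n-i}}n ,
$$
with independent chi-square variables. Since $\|\chi_l^2\|_{L^2}\le l+1$, its $L^2$ norm on $\mathcal D$ is at most
$$
n^C\frac{n!}{(n-k)!\,n^k}\le n^{C+1}\exp\{-n[\hat d+(1-\hat d)\log(1-\hat d)]\}.
$$
Combine this with (13), the Cauchy–Schwarz inequality, and the bound $x-z+x\log(z/x)\le-(\sqrt x-\sqrt z)^2$ for $x=1-\hat d$ and $z=\omega$. This gives
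$$
P(E\cap\mathcal D)\le n^C\int_{\mathcal D}q_{v,\rho/v}\;e^{-n(\sqrt{\rho/v}-\sqrt{1-\hat d})^2}\;\mathcal G(E)^{1/2}.
$$

On $\mathcal D$, and in the relevant range of parameters, the derivatives of $\log q_{\tau,\omega}$ in $(\tau,\omega)$ are polynomially bounded. We may thus round $(v,\rho/v)$ to a grid of polynomial size, at the cost of a constant factor:
$$
P(E\cap\mathcal D)\le n^C\sum_{(\tau,\omega)}\mathbb E_{Q_{\tau,\omega}}\Big[\mathbb 1_{\mathcal D}\,\mathbb 1\{|v-\tau|\le n^{-1}\}\,e^{-n(\sqrt\omega-\sqrt{1-\hat d})^2}\,\mathcal G(E)^{1/2}\Big]. \tag{14}
$$

**Step 3: localization.** Let $\epsilon_n=\sqrt{\log n/n}$, $u=1/\tau$ and $\alpha=\lambda u/\omega$. Under $Q_{\tau,\omega}$, the variables $h_j^2/\tau^2$, $|b_j|/\tau$ and $\mathbb 1\{b_j\ne0\}$ are independent across $j$ and uniformly sub-exponential. By Bernstein's inequality, the terms of (14) sum to at most $n^{-N}/2$, apart from those whose grid point satisfies
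$$
|F_1(u,\alpha)|+|1-d(u,\alpha)-\omega|\le C_N\epsilon_n,\qquad
\langle|\mathrm{soft}(uB+Z;\alpha)|\rangle\le Cu+C_N\epsilon_n .
$$

Such points $(u,\alpha)$ stay in a compact subset of $(0,\infty)^2$. Indeed, $u\le2/\sigma$. If $u\to0$ along a subsequence, the second inequality forces $\alpha\to\infty$, and then $F_1\to-1$, a contradiction. Since $\omega\le1+o(1)$, $\alpha$ is bounded below. If $\alpha\to\infty$, then $d\to0$ and $\omega=\lambda u/\alpha\to0$, again a contradiction.

It follows that $\|F(u,\alpha)\|\le C_N\epsilon_n$. The zero of $F$ is unique and its Jacobian there is invertible. So $(\tau,\omega)$ lies within $C_N\epsilon_n$ of the solution of (1).

For these grid points, $dQ_{\tau,\omega}/dQ$ is a product of $n+p$ independent likelihood ratios, each with second moment at most $1+C_N\epsilon_n^2$. Hence $Q_{\tau,\omega}(E)\le n^{C_N}Q(E)^{1/2}$. By Jensen's inequality, the corresponding term of (14) is at most $Q_{\tau,\omega}(E)^{1/2}$. Summing over the grid proves the theorem. ∎

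### Proof of Lemma 2

The $x_j$ are independent with bounded densities, so $|A|\prec n\ell$. All coordinates of $w,h,g,r$ are $O_\prec(1)$. Empirical averages such as $|T|/n$, $h_T^Ts_T/n$, $\hat V=v^2-\|h_T\|^2/n$ and $\|r\|^2/n$ are within $O_\prec(\ell+n^{-1/2})$ of $d$, $m$, $V$ and $\omega^2\tau^2$.

We now condition on $(w,r)$. In an orthonormal basis of $r^\perp$, the matrix $\tilde X$ has $n-1$ independent rows with law $\mathcal N(0,\Sigma/n)$. We have $(\sigma^2/v^2)I\le\Sigma\le I$, and $|T\cup A|\le(1-\omega/2)n$ w.o.p. This proves the singular value bounds.

Regressing $\tilde X_{T^c}$ on $\tilde X_T$ gives, for $j\notin T$,
$$
X_j=G'_j+\frac{g_j}{\|r\|^2}\,r-\frac{h_j}{n\hat V}\,\tilde X_Th_T-\frac{\vartheta h_j}n\,G'h_{T^c}. \tag{15}
$$
Here the columns of $G'$ are i.i.d. Gaussian vectors of $r^\perp$ with coordinate variance $1/n$, independent of $X_T$. The coefficient $\vartheta=O(1)$ is defined by
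$$
\big(I-h_{T^c}h_{T^c}^T/(n\hat V)\big)^{1/2}=I-\vartheta\,h_{T^c}h_{T^c}^T/n .
$$

*Parts (a) and (b).* The law of $(I-P_T)r$ is invariant under rotations fixing $r$, so its coordinates are $O_\prec(1)$. The vector $(I-P_T)\tilde X_Th_T$ is an $O_\prec(1)$ multiple of it. The vector $(I-P_T)G'h_{T^c}$ is conditionally Gaussian with bounded coordinate variances.

Completing each $G'_j$ with an independent component along $r$ changes $(I-P_T)G'_j$ by $O_\prec(1/n)$ entrywise. So (15) proves (b). The error matrix in (b) has operator norm $O_\prec(\sqrt\ell)$. The matrix $G^{\circ T}(I-P_T)G^\circ$ is Wishart, and it equals $(1-|T|/n)I+O_\prec(\sqrt\ell)$ in operator norm. This completes (a).

*Part (c).* All approximations below have errors $O_\prec(\ell+n^{-1/2})$, entrywise or in relative terms. Since $\lambda^2/(\omega\tau)^2=\alpha^2$, we have
$$
X_T^TX_T=\Sigma_{TT}^{1/2}\,\mathcal W\,\Sigma_{TT}^{1/2}+\frac{\hat\alpha^2}n\,s_Ts_T^T,\qquad\hat\alpha^2=\frac{n\lambda^2}{\|r\|^2}\approx\alpha^2,
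$$
where $n\mathcal W$ is a standard Wishart matrix with $n-1$ degrees of freedom. For a fixed vector $z$, the regression formula for a column of an inverse Wishart matrix gives
$$
\mathcal W^{-1}z\overset{\mathcal L}=\frac n{\chi^2_{n-|T|}}\Big(z+\frac{\|z\|}{\chi_{n-|T|+1}}\,\zeta^\perp\Big),
$$
where $\zeta^\perp$ is the projection on $z^\perp$ of a standard Gaussian vector $\zeta_T$.

Take $z=\Sigma_{TT}^{-1/2}s_T$. Since $\Sigma_{TT}^{-1}=I+h_Th_T^T/(n\hat V)$, we have $\|z\|^2\approx n\Xi$ and
$$
\Sigma_{TT}^{-1/2}\mathcal W^{-1}z\approx\omega^{-1}\big[s_T+(m/V)h_T+\sqrt{\Xi/\omega}\,\zeta_T\big].
$$
By the Sherman–Morrison formula, $-\dot b$ is this vector multiplied by a scalar close to $(1+\alpha^2\Xi/\omega)^{-1}=c\omega$. This is the first formula in (c).

That formula and $1-c\omega=c\alpha^2\Xi$ imply
$$
\|\dot r\|^2=-s_T^T\dot b\approx nc\Xi,\qquad r^T\dot r=\lambda\|\dot r\|^2,\qquad\tilde X_T^T\dot r\approx c\omega\,s_T .
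$$
In particular, the projection of $\dot r$ on $r^\perp$ has squared norm close to $nc^2\omega\Xi$. Multiply (15) by $\dot r$. The first three terms give the three terms of the second formula in (c), and the last is $O_\prec(n^{-1/2})$. Given $(w,r,X_T)$, the variables $G_j'^T\dot r$ are i.i.d. centered Gaussian. Normalizing them defines $\zeta_{T^c}$. ∎

### Proof of Lemma 3

We work under $Q$. Consider the restricted problem
$$
\min_\Delta\ \tfrac12\|r+\Delta y-X\Delta\|^2+(\lambda+\Delta\lambda)\,s^T\Delta,
$$
over vectors $\Delta$ supported on $T\cup A$ with $s_j(b_j+\Delta_j)\ge0$ for $j\in A$. Its solution vanishes when there is no perturbation. By Lemma 2(a) and strong convexity, the solution is $C$-Lipschitz in $(\Delta y,\sqrt n\Delta\lambda)$. Hence $\Delta_T$ and $\Delta g_J=X_J^T(\Delta y-X\Delta)$ have norm at most $C\eta\sqrt n$.

Given $(w,r)$, the law of $X$ is invariant under rotations of the $T$-coordinates that fix $(s_T,h_T)$. It is also invariant under rotations of the $J$-coordinates that fix $(g_J,h_J)$. The vectors $\Delta_T$ and $\Delta g_J$ are equivariant under these rotations.

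Each of the two fixed pairs has entries $O_\prec(1)$. Its Gram matrix, divided by $n$, has a nonsingular limit; for the second pair this uses $\nu\ne\delta_0$. The component of $\Delta_T$ or $\Delta g_J$ in the plane spanned by the pair therefore has entries $O_\prec(\eta)$. The orthogonal component has a uniformly distributed direction in a space of dimension at least $n/C$, so the same bound holds for it. Thus
$$
\|\Delta_T\|_\infty+\|\Delta g_J\|_\infty\prec\eta .
$$
A fine grid and the Lipschitz property make this bound simultaneous in the perturbation.

Since $\ell=n^a\eta$, the signs on $T$ are preserved and the dual constraints on $J$ remain strict. So $b+\Delta$ is the unique solution of the perturbed lasso. Put $\xi_j=s_j(b_j+\Delta_j)$ for $j\in A$. Eliminating $\Delta_T$ and using $P_Tr=\lambda\dot r$ gives (5). Since $|g_j|-\lambda=x_j-\omega\xi^0_j$, the optimality conditions on $A$ are those of (6). Theorem 3 transfers the statement to $P$. ∎

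### Proof of Proposition 1

For fixed $\lambda$, the bounds $E_n\prec n^{-1/2}$ and $D_n\prec n^{1/2}$ are immediate under $Q$, so they hold under $P$. Apply Lemma 3 with $\eta=1/n$ and arbitrarily small $a$ on a grid of mesh $1/n$. It shows that the path is $C\sqrt n$-Lipschitz on $\Lambda$ w.o.p., and that $|S(\lambda)|$ varies by $O_\prec(1)$ within each cell. The two bounds are therefore simultaneous in $\lambda$. Using other values of $\eta$, and subdividing long intervals, also gives
$$
|S(\lambda)\,\triangle\,S(\lambda')|\prec n|\lambda-\lambda'|+1. \tag{16}
$$

Now take $\ell=0$ in Lemma 2(c). Recall that $\varepsilon=r+Xh$ and $1-c\omega=c\alpha^2\Xi$. Using (2) and (11), we obtain, up to errors $O_\prec(n^{-1/2})$,
$$
L_n'=\frac2nh_S^T\dot b\approx-2c\Big(m+\frac mV(\tau^2-V)\Big)=R_n',\qquad
\frac{(\|r\|^2)'}n\approx2\lambda c\Xi=(\omega^2\tau^2)',
$$
$$
\frac{\varepsilon^T\dot r}n\approx\lambda c\Xi+m+\frac{1-c\omega}\lambda\big(\omega\sigma^2-\omega^2\tau^2-\lambda m\big)-\frac{c\omega m}V(V-\sigma^2)=\sigma^2\omega' .
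$$
These estimates hold under $P$ for each $\lambda$. By Fubini's theorem, w.o.p. they fail only on a set of weights of Lebesgue measure at most $1/n$. On that set the derivatives are bounded, by the Lipschitz property.

Integrating proves (7). For the field $\mathsf u=X\hat\beta(\lambda')-X\hat\beta(\lambda)=r(\lambda)-r(\lambda')$, it also gives
$$
\sigma^{-2}\varepsilon^T\mathsf u=n\{d(\lambda')-d(\lambda)\}+O_\prec\big(\sqrt n\,|\lambda'-\lambda|+1\big). \tag{17}
$$

View $\mathsf u$ as a function of $\varepsilon$, with $X$ fixed. By (F1),
$$
\operatorname{div}\mathsf u=|S(\lambda')|-|S(\lambda)|,\qquad
\|\nabla\mathsf u\|_{\rm HS}^2=\|P_{S(\lambda')}-P_{S(\lambda)}\|_{\rm HS}^2\le|S(\lambda)\,\triangle\,S(\lambda')| .
$$
Also $\|\mathsf u\|\prec\sqrt n\,|\lambda'-\lambda|$. Meyer's inequality, (16) and (17) now give the increment bound in (8) for fixed $\lambda,\lambda'$. The grid argument makes it simultaneous. ∎

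### Proof of Theorem 4

Set
$$
a=0.01,\qquad\eta=n^{-1/3+0.05},\qquad\ell=n^a\eta,\qquad\mathcal W_n=\{\lambda:|\lambda-\lambda_n|\le n^{-1/3+a}\}.
$$
Write $\varepsilon=\varepsilon_0+\eta\varepsilon_1$, where $\varepsilon_1\sim\mathcal N(0,I)$ and $\varepsilon_0\sim\mathcal N(0,\sigma_0^2I)$ are independent and $\sigma_0^2=\sigma^2-\eta^2$. Let $\mathcal F$ be generated by $(X,\varepsilon_0)$.

We apply Section 3.1 to the response $X\beta+\varepsilon_0$, the weight $\lambda_n$ and the noise level $\sigma_0$. The objects $x,\dot x,T,A,U,M$ and the scalar $\omega$ refer to this problem. The centering $d(\lambda)$ still refers to the noise level $\sigma$. We work on an $\mathcal F$-measurable event of overwhelming probability on which the bounds of Lemma 2(a) and $\|\dot x\|_\infty\prec1$ hold.

Given $\mathcal F$, the vector $Z=M^{-1/2}U^T\varepsilon_1$ is standard Gaussian. Define
$$
z_j(\lambda)=\frac{x_j+(\lambda-\lambda_n)\dot x_j}{\eta\sqrt\omega},\qquad
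Y_n(\lambda)=\sum_{j\in A}\big[\mathbb 1\{Z_j+z_j(\lambda)>0\}-\Phi(z_j(\lambda))\big],
$$
where $\Phi$ is the standard normal distribution function. Steps 1 and 2 prove the strong approximation
$$
\sup_{\lambda\in\mathcal W_n}\big|D_n(\lambda)-D_n(\lambda_n)-Y_n(\lambda)+Y_n(\lambda_n)\big|\prec n^{1/3-a}. \tag{18}
$$

**Step 1: conditional fluctuations.** Fix $\lambda\in\mathcal W_n$, and put $\Gamma=(M/\omega)^{1/2}$ and $z=z(\lambda)$. Apply Lemma 3 with $\Delta y=\eta\varepsilon_1$ and set $\chi=\sqrt\omega\,\xi/\eta$. By (6), $\Gamma\chi$ is the projection of $Z+\tilde z$ onto the cone $\Gamma\,\mathbb R_+^A$, where
$$
\tilde z=\Gamma^{-1}\Big\{z+\frac{(M-\omega I)\xi^0}{\eta\sqrt\omega}\Big\}.
$$
This defines $\chi$ for every value of $Z$. With $I_\lambda=\operatorname{supp}\chi$, we have $S(\lambda)=T\cup I_\lambda$ w.o.p.

The optimality conditions read $\chi=(Z+z+\varrho)_+$, where
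$$
\varrho=(\Gamma-I)Z+\frac{(M-\omega I)\xi^0}{\eta\sqrt\omega}-(\Gamma^2-I)\chi .
$$
We have $\|\Gamma-I\|\prec\sqrt\ell$, and the vectors $Z$, $z$, $\xi^0/\eta$ and $\chi$ all have norm $O_\prec(n^a\sqrt{n\ell})$. Hence $\|\varrho\|\prec n^{-0.12}\sqrt{n\ell}$. Let $I^0_\lambda=\{j:Z_j+z_j>0\}$. Then
$$
|I_\lambda\triangle I_\lambda^0|\le\#\{j:|Z_j+z_j|\le n^{-0.08}\}+n^{0.16}\|\varrho\|^2\prec n^{-0.08}\,n\ell=n^{2/3-2a}.
$$

The Jacobian of $Z\mapsto\Gamma\chi$ is almost everywhere the orthogonal projection $\Pi_\lambda$ onto the span of the columns of $\Gamma$ indexed by $I_\lambda$. It is within $O_\prec(\sqrt\ell)$ of $\operatorname{diag}(\mathbb 1_{I_\lambda})$ in operator norm. So the field $\mathsf v(Z)=\Gamma\chi-(Z+z)_+$ satisfies
$$
\operatorname{div}\mathsf v=|I_\lambda|-|I_\lambda^0|,\qquad
\|\mathsf v\|+\|\nabla\mathsf v\|_{\rm HS}+\|(\nabla\mathsf v)Z\|\prec n^{1/3-a}. \tag{19}
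$$

Write $\operatorname{div}\mathsf v=(\operatorname{div}\mathsf v-Z^T\mathsf v)+Z^T\mathsf v$. Apply Meyer's inequality to the first term, conditionally on $\mathcal F$. Apply the Poincaré inequality to the second, whose gradient is $\mathsf v+(\nabla\mathsf v)Z$. This yields
$$
|S(\lambda)|-\mathbb E\big[|S(\lambda)|\,\big|\,\mathcal F\big]=Y_n(\lambda)+O_\prec(n^{1/3-a}). \tag{20}
$$

**Step 2: the conditional mean.** Let $\mathsf u=X\hat\beta(\lambda)-X\hat\beta(\lambda_n)$. Let $\bar{\mathsf u}=\mathbb E[\mathsf u\mid\mathcal F]$, viewed as a function of $\varepsilon_0$ with $X$ fixed. Integration by parts in $\varepsilon_1$ gives
$$
\mathbb E\big[\operatorname{div}\mathsf u-\sigma^{-2}\varepsilon^T\mathsf u\,\big|\,\mathcal F\big]
=\frac{\sigma_0^2}{\sigma^2}\big(\operatorname{div}\bar{\mathsf u}-\sigma_0^{-2}\varepsilon_0^T\bar{\mathsf u}\big). \tag{21}
$$
We have $\|\bar{\mathsf u}\|\prec n^{1/6+a}$ and $\nabla\bar{\mathsf u}=\mathbb E[P_{S(\lambda)}-P_{S(\lambda_n)}\mid\mathcal F]$. Moreover, w.o.p.,
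$$
P_{S(\lambda)}=P_T+UM^{-1/2}\,\Pi_\lambda\,M^{-1/2}U^T,
$$
and $UM^{-1/2}$ is an $\mathcal F$-measurable isometry. By (19),
$$
\|\nabla\bar{\mathsf u}\|_{\rm HS}\prec\|\Phi(z(\lambda))-\Phi(z(\lambda_n))\|+n^{1/3-a}
\prec\sqrt{n\ell}\ \frac{n^{-1/3+a}}\eta+n^{1/3-a}\prec n^{1/3-a}.
$$
Meyer's inequality in $\varepsilon_0$ shows that (21) is $O_\prec(n^{1/3-a})$. Together with (17), this gives
$$
\mathbb E[D_n(\lambda)-D_n(\lambda_n)\mid\mathcal F]\prec n^{1/3-a}.
$$

Combined with (20), this proves (18) on a grid of mesh $1/n$. Within a cell, $D_n$ varies by $O_\prec(1)$, by (8). The conditional expected number of jumps of $Y_n$ in a cell is $O_\prec(\ell/\eta)$, so $Y_n$ varies there by $O_\prec(n^a)$. This proves (18).

**Step 3: the intensity of jumps.** Given $\mathcal F$, the summands of $Y_n$ are independent, and each has at most one jump. The total jump intensity at $\lambda$ is
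$$
\pi_n(\lambda)=\sum_{j\in A}\frac{|\dot x_j|}{\eta\sqrt\omega}\,\phi(z_j(\lambda)).
$$
On $\mathcal W_n$, replacing $z_j(\lambda)$ by $z_j(\lambda_n)$ changes this sum by $O_\prec(n^{0.97})$. Under $Q$, replacing $\dot x_j$ by the main term of (4) changes it by $O_\prec(n^{1+a}\ell)$.

What remains is a sum of $p$ independent variables, with fluctuations $O_\prec(\sqrt{n\ell}/\eta)$. All three errors are smaller than $n$ by a power of $n$. The joint density of $(x_j,s_j)$ at $(0,\iota)$ is $\phi(\alpha-\iota\beta_j/\tau)/(\omega\tau)$, and $\ell/\eta\to\infty$. The mean of the sum is therefore $n(\kappa(\lambda_0)+o(1))$. By Theorem 3, w.o.p. under $P$,
$$
\sup_{\lambda\in\mathcal W_n}|\pi_n(\lambda)/n-\kappa(\lambda_0)|\le o(1). \tag{22}
$$
Also, each summand has conditional probability $O_\prec(n^{-0.04})$ of jumping in $\mathcal W_n$.

**Step 4: weak convergence.** Condition on $\mathcal F$, on the event where the conclusions of Step 3 hold. Put
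$$
\bar Y_n(t)=n^{-1/3}\{Y_n(\lambda_n+tn^{-1/3})-Y_n(\lambda_n)\}.
$$
By (22), an increment of $\bar Y_n$ over $[t,t']$ has variance $\kappa(\lambda_0)(t'-t)+o(1)$. Increments over disjoint intervals have covariance $o(1)$, because individual jump probabilities tend to zero. The summands are bounded by $2n^{-1/3}$. Lindeberg's theorem thus gives the finite-dimensional distributions of $\sqrt{\kappa(\lambda_0)}\,W$.

Next symmetrize the sum with independent signs and condition on the jump times. The symmetrized process is a simple random walk run along these times. If $\mathcal J$ is the number of jumps in $[t,t']\subset[-n^a,n^a]$, Doob's inequality gives
$$
\mathbb E\Big[\sup_{t\le t''\le t'}|\bar Y_n(t'')-\bar Y_n(t)|^4\,\Big|\,\mathcal F\Big]
\le Cn^{-4/3}\,\mathbb E[\mathcal J^2\mid\mathcal F]
\le C\{(t'-t)^2+n^{-2/3}(t'-t)\}. \tag{23}
$$
Splitting a compact interval into pieces of length $\delta$, and letting $\delta\to0$, gives asymptotic equicontinuity. With (18), this proves the weak convergence of $\bar D_n$.

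By (23), the conditional probability that $|\bar Y_n(t)|>\epsilon t^2/2$ for some $t$ with $2^i\le|t|\le\min(2^{i+1},n^a)$ is at most $C\epsilon^{-4}2^{-6i}$. Summing over $i$ and using (18) proves (9) in the range $|t|\le n^a$. In the range $|t|>n^a$, (8) gives $|\bar D_n(t)|/t^2\prec n^{-3a/2}$. ∎

### Proof of Proposition 2

Fix $\lambda$ and a small $a>0$. Take $\eta=n^{a-1/2}$ and $\ell=n^{2a-1/2}$. Let $r_i(t)$ be the $i$-th residual of the lasso with response $y-te_i$, where $e_i$ is the $i$-th basis vector and $|t|\le n^a$.

If $r_i(t)=0$, this lasso satisfies the optimality conditions of the problem without observation $i$. By uniqueness, $t$ is then the leave-one-out residual. We expand $r_i(t)$ under $Q$.

**Step 1: leverages.** Let $\mathsf D$ be a diagonal matrix depending only on $(w,r)$. Given $(w,r)$, the law of $P_T$ is invariant under conjugation by a Haar rotation $O$ fixing $r$. The map $O\mapsto\operatorname{tr}(\mathsf DOP_TO^T)$ is $2\|\mathsf D\|_{\rm HS}$-Lipschitz. Computing its mean and using (F3),
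$$
\operatorname{tr}(\mathsf DP_T)-\frac{|T|}n\operatorname{tr}\mathsf D\ \prec\ \frac{\|\mathsf D\|_{\rm HS}}{\sqrt n}+\frac{|r^T\mathsf Dr|}{\|r\|^2}+\frac{|\operatorname{tr}\mathsf D|}n .
$$
Put $\varsigma_i=(P_T)_{ii}-|T|/n$. The choices $\mathsf D=e_ie_i^T$ and $\mathsf D=\operatorname{diag}(r_i^2)$ give
$$
\varsigma_i\prec n^{-1/2},\qquad\sum_ir_i^2\varsigma_i\prec1 . \tag{24}
$$

**Step 2: the response to one observation.** Let $u=U^Te_i$. By Lemma 2(b), $\|u\|^2\prec\ell$. By (5),
$$
r_i(t)=r_i-t\{1-(P_T)_{ii}\}-u^T(\xi-\xi^0).
$$
The optimality conditions of (6) read
$$
\omega\xi=\big(x_A-tu-(M-\omega I)(\xi-\xi^0)\big)_+ ,
$$
and strong convexity gives $\|\xi-\xi^0\|\le C\|tu\|$. Hence
$$
\omega\,u^T(\xi-\xi^0)=\sum_{j\in A}u_j\{(x_j-tu_j)_+-(x_j)_+\}+O_\prec(n^a\ell^{3/2}).
$$

By Lemma 2(b) and (24), $u_j=u_j^\circ+O_\prec(\ell/\sqrt n)$, where the $u_j^\circ$ are i.i.d. $\mathcal N(0,\omega/n)$ and independent of $w$. Replacing $u_j$ by $u_j^\circ$ in the sum costs $O_\prec(n^a\ell^2)$. Each summand then equals
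$$
-t(u_j^\circ)^2\,\mathbb 1\{x_j>0\}+k(x_j,u_j^\circ),\qquad k(x,u)=u\,(|tu|-|x|)_+\,\mathbb 1\{xtu>0\}.
$$

We have $k(-x,-u)=-k(x,u)$ and $|k(x,u)|\le|t|u^2$. The densities of the $x_j$ are uniformly Lipschitz near zero. So $\sum_{j\in A}k(x_j,u_j^\circ)$ has mean $O(n^a\ell^2)$, and by Bernstein's inequality its fluctuations are $O_\prec(n^a\sqrt{\ell/n})$. Likewise,
$$
\sum_{j\in A}(u_j^\circ)^2\,\mathbb 1\{x_j>0\}=\omega\,\frac{|S\cap A|}n+O_\prec(\sqrt{\ell/n}).
$$
Since $|T|+|S\cap A|=|S|$, we conclude, with $\hat d=|S|/n$, that
$$
r_i(t)=r_i-t(1-\hat d-\varsigma_i)+O_\prec(n^{4a-3/4}). \tag{25}
$$
A fine grid makes (25) simultaneous in $i$ and $t$. By the Lipschitz property in Lemma 3, it remains true if the left-hand side is computed at any weight $\lambda'$ with $|\lambda'-\lambda|\le n^{-2}$. Both (24) and (25) transfer to $P$.

**Step 3: conclusion.** W.o.p., $1-\hat d-\varsigma_i\ge\omega/2$ for all $i$, and $r_i\prec1$. The continuous function $r_i(t)$ therefore vanishes somewhere in $[-n^a,n^a]$. By (25), the $i$-th leave-one-out residual at $\lambda'$ is
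$$
\frac{r_i}{1-\hat d-\varsigma_i}+O_\prec(n^{4a-3/4}).
$$
Squaring, averaging and expanding in $\varsigma_i$, we obtain from (24)
$$
\mathrm{CV}(\lambda')=\mathrm{GCV}(\lambda)+\frac2{n(1-\hat d)^3}\sum_ir_i^2\varsigma_i+O_\prec(n^{4a-3/4})=\mathrm{GCV}(\lambda)+O_\prec(n^{4a-3/4}).
$$
Proposition 1 gives $\mathrm{GCV}(\lambda')-\mathrm{GCV}(\lambda)\prec n^{-1}$. Take a union bound over a grid of mesh $n^{-2}$ in $\Lambda$. Since $a$ is arbitrarily small, the proposition follows. ∎
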